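# Critical percolation on locally tree-like expanders has the Erdős–Rényi scaling limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take any sequence of regular expanders whose girth or degree tends to infinity, however slowly. We prove that bond percolation has a critical window of relative width $n^{-1/3}$, in which the cluster sizes divided by $n^{2/3}$ converge to Aldous's multiplicative coalescent. The graphs need not be transitive or random. The theorem also covers all Ramanujan graphs and a class of irregular expanders, with constants given by the Perron vector of the non-backtracking matrix.

## 1. The problem and the result

Let $\mathbf Z(\lambda)$ be the decreasing sequence of excursion lengths of $W(s)+\lambda s-s^2/2$ above its running minimum, where $W$ is Brownian motion. Aldous [Al] proved that this is the limit of the rescaled component sizes of $G(n,(1+\lambda n^{-1/3})/n)$. We ask whether percolation on a deterministic expander has the same critical behaviour.

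### Previous results

* Alon, Benjamini and Stacey [ABS] showed that $d$-regular expanders with girth tending to infinity have threshold $1/(d-1)$. Krivelevich, Lubetzky and Sudakov [KLS] found the size of the giant. These results, like those for large degrees in [DK, CMW], stay a constant factor away from criticality.
* Nachmias [Na] found the width of the window and the order $n^{2/3}$ for *transitive* expanders of girth at least about $\frac23\log_{d-1}n$. He did not obtain a limit law. The triangle-condition theory of [BCHSS] also assumes transitivity.
* Blanc-Renaudie, Broutin and Nachmias [BBN], building on [HN], proved the scaling limit for a class of *transitive* graphs of *degree tending to infinity*. It contains the hypercube and high-degree expanders of *logarithmic girth*.
* The limit is also known for high-dimensional tori [BN], random regular graphs [NP], and suitable graphs converging to a graphon [BBBSW]. Goswami and Pal [GP] treat bounded-degree expanders in a different model, the metric-graph Gaussian free field.

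To my knowledge, even the order $n^{2/3}$ was open in the setting of [ABS], and the limit law was not known for any explicit family of bounded-degree expanders.

### Statement

Let $G=G_n$ be a connected simple graph with $n$ vertices and minimum degree at least 3. A directed edge is written $e=(e^-,e^+)$, with reversal $\bar e$. Sums over $e,f$ run over directed edges. The non-backtracking matrix is
$$B(e,f)=\mathbf 1\{e^+=f^-,\ f\ne\bar e\}.$$
Let $\rho$ be its Perron eigenvalue, and let $h>0$ satisfy $Bh=\rho h$ and $\sum_e h(e)=n\rho$. Put
$$\kappa=\frac1{n\rho}\sum_e h(e)h(\bar e),\qquad 
\beta=\frac1{n\rho^3}\sum_v\ \sum_{\substack{e_1,e_2,e_3\text{ distinct}\\ e_i^-=v}}h(e_1)h(e_2)h(e_3).$$

We assume the following, with $\gamma>0$ and $R$ independent of $n$.

* **(H1)** The second largest eigenvalue of simple random walk is at most $1-\gamma$. Bipartite graphs are allowed.
* **(H2)** $\max h\le R\min h$.
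* **(H3)** For each fixed $k$, only $o(n\rho)$ vertices lie on cycles of length at most $k$.

Let $\mathcal C_1,\mathcal C_2,\dots$ be the clusters in decreasing order of size. Let $\chi(p)$ be the expected size of the cluster of a uniform vertex.

**Theorem 1.** Under (H1)–(H3) there is $p_c=p_c(G_n)=(1+o(1))/\rho$ with the following properties. For $\lambda\in\mathbb R$ put $p(\lambda)=p_c(1+\lambda\beta^{2/3}\kappa^{-1}n^{-1/3})$.

**(a)** At $p(\lambda)$,
$$\beta^{1/3}n^{-2/3}(|\mathcal C_1|,|\mathcal C_2|,\dots)\Longrightarrow\mathbf Z(\lambda)\quad\text{in }\ell^2 .$$
Under the monotone coupling, the convergence holds jointly for finitely many $\lambda$, and the limit is the standard multiplicative coalescent.

**(b)** $\beta^{2/3}n^{-1/3}\chi(p(\lambda))\to\mathbb E\|\mathbf Z(\lambda)\|^2$.

**(c)** If $G_n$ is $d$-regular with girth at least $(\frac23+\varepsilon)\log_{d-1}n$, for fixed $d$ and $\varepsilon>0$, then one may take $p_c=1/(d-1)$.

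By monotonicity, $n^{-2/3}|\mathcal C_1|$ tends in probability to $0$ or $\infty$ when $n^{1/3}(p/p_c-1)$ tends to $-\infty$ or $+\infty$ respectively.

The theorem applies to the following families.

1. **Regular expanders with girth or degree tending to infinity.** Here $h$ is constant, $\rho=d-1$, $\kappa=(d-1)/d$ and $\beta=(d-1)(d-2)/d^2$.
2. **Every sequence of connected Ramanujan graphs of degree at least 3.** For fixed degree such graphs converge locally to the tree [AGV], which gives (H3). Part (c) covers the bipartite Lubotzky–Phillips–Sarnak graphs.
3. **Locally tree-like multipartite expanders** in which each vertex of class $i$ has exactly $d_{ij}$ neighbours in class $j$, for a fixed matrix $(d_{ij})$. Here $h(e)$ depends only on the classes of $e^-$ and $e^+$, so (H2) holds.

The theorem concerns cluster sizes. It makes no claim about their metric structure, or about bounded-degree expanders with a positive density of short cycles.

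### Method

Gamarnik and Misra [GM] study a multitype exploration by weighting directed edge types with the Perron vector of the mean matrix. This gives a one-dimensional Lyapunov function. We make every directed edge of $G$ its own type, so that the mean matrix is $pB$. The Perron weighting turns the branching inequalities into inequalities for a rapidly mixing Markov chain. It forces connection probabilities to align with $h$, and this replaces transitivity.

The final strategy comes from [BBN]: sprinkle onto large barely subcritical clusters, and compare with a multiplicative graph in Frobenius norm. The diagram bounds follow [AN]. Non-backtracking walks were used for percolation in [Na, HN], and operator interpolation in [Hu1].

## 2. Notation and tools

Constants $c,C$ depend only on $\gamma,R$ and on fixed exponents. Inequalities are asserted for large $n$, and all statements apply to subsequences. Paths are self-avoiding. From $Bh=\rho h$ and (H2) we get $\rho\ge2$ and $\deg(v)\asymp\rho$. Hence $h,\kappa,\beta\asymp1$.

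For a subgraph $\Gamma$, let $\tau^\Gamma(x,y)$ be the probability that $x$ and $y$ are connected in $\Gamma$, taken to be zero if either is absent. Put $\chi_x^\Gamma=\sum_y\tau^\Gamma(x,y)$. We omit the superscript when $\Gamma=G$. The graphs $G-e$ and $G-v$ are obtained by deleting an undirected edge and a vertex. Set
$$T=(\tau(x,y)),\quad w(x)=1+(\chi_x/\chi)^2,\quad \theta=p\rho,\quad\theta_+=\max(\theta,1),\quad Y_k=\sum_i|\mathcal C_i|^k .$$
Thus $\mathbb EY_2=n\chi$ and $\chi_x\le\chi w(x)$.

A sequence $p=p_n$ is **admissible** if $\theta\le1+o(1)$ and $\chi=O(n^{1/3})$. Terms $o(1)$ may depend on the sequence, but the constants $c,C$ do not.

We use the Harris and BK inequalities and Russo's formula [Gr]. We also use the tree-graph inequality [AN]. It bounds the probability that $k$ given vertices lie in one cluster by a sum over trivalent trees with these leaves and over positions of the internal vertices. Each term is the product of $\tau$ along the $2k-3$ edges.

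**Fact A** ([Al], Propositions 4 and 5, Corollary 24, Lemma 25). For each $n$ let $(x_i)$ be a finite positive vector, and put $\sigma_r=\sum x_i^r$. Let $\zeta_{ij}=\zeta_{ji}$ be independent standard exponentials, and join $i,j$ when $\zeta_{ij}\le qx_ix_j$. The mass of a component is the sum of its $x_i$. Suppose
$$\sigma_2\to0,\qquad\sigma_3/\sigma_2^3\to1,\qquad \max x_i/\sigma_2\to0,\qquad q_0-1/\sigma_2\to0.\tag{1}$$
Then the ordered masses at $q=q_0+\lambda$ converge in law in $\ell^2$ to $\mathbf Z(\lambda)$. For finitely many $\lambda$ they converge jointly to the standard multiplicative coalescent. Also $\mathbb E\|\mathbf Z(\lambda)\|^2<\infty$.

Finally, let $y,y'$ be decreasing nonnegative vectors, with each partial sum of $y'$ at least that of $y$. Summation by parts gives $\langle y',y\rangle\ge\|y\|^2$, so
$$\|y'-y\|^2\le\|y'\|^2-\|y\|^2.\tag{2}$$
This applies when $y'$ arises from $y$ by merging blocks and adding mass.

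## 3. The Perron weighting

Define
$$P(e,f)=\frac{B(e,f)h(f)}{\rho h(e)},\qquad \pi(e)=\frac{h(e)h(\bar e)}{n\rho\kappa},\qquad K_m=\frac1m\sum_{j=0}^{m-1}P^j .$$
Since $B(e,f)=B(\bar f,\bar e)$, the function $e\mapsto h(\bar e)$ is a left Perron vector. So $P$ is a Markov kernel with stationary law $\pi$. Write $\Pi g=\pi(g)$.

The norm $\|\cdot\|_r$ refers to $\pi$ on directed edges and to the uniform probability measure on vertices. For matrices, $\|\cdot\|_{\rm op}$ and $\|\cdot\|_F$ are the usual operator and Frobenius norms.

**Lemma 2.** For $2\le r<\infty$, the norm of $K_m-\Pi$ on $L^r(\pi)$ is at most $\delta_r(m)$, where $\delta_r(m)$ is independent of $n$ and tends to $0$ as $m\to\infty$.

*Proof.* Let $v$ have degree $d$. The allowed transitions from edges entering $v$ to edges leaving $v$ form $K_{d,d}$ minus a perfect matching. This graph has Laplacian gap $d-2\asymp\rho$. Let $g_v$ be the average of $g$ over these $2d$ directed edges. Since $\pi(e)P(e,f)\asymp B(e,f)/(n\rho^2)$,
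$$\langle g,(I-P)g\rangle_\pi=\tfrac12\sum_{e,f}\pi(e)P(e,f)(g(e)-g(f))^2\ge\frac c{n\rho}\sum_e\big[(g(e)-g_{e^+})^2+(g(e)-g_{e^-})^2\big].$$
The last sum is at least $\frac12\sum_e(g_{e^+}-g_{e^-})^2$. By (H1), this is at least $\gamma\sum_e(g_{e^+}-g_*)^2$ for some constant $g_*$. Together these bounds give $\langle g,(I-P)g\rangle_\pi\ge c\operatorname{Var}_\pi g$.

So $I-P$ has an inverse of norm at most $C$ on mean-zero functions. Since $K_m(I-P)=(I-P^m)/m$, the $L^2$ norm of $K_m-\Pi$ is at most $C/m$. Its $L^\infty$ norm is at most 2. Apply the Riesz–Thorin theorem. ∎

Let $T_{k,l}(x,y)$ be the probability that some open path from $x$ to $y$ has length in $[k,l)$.

**Lemma 3.** For each $r\in[2,\infty)$ there is $m$ such that, for admissible $p$, all $u\ge0$ and all $0\le k<l\le\infty$,
$$\|T_{k,l}u\|_r\le C2^{-k/m}\|u\|_r+C\|T_{0,l}u\|_1 .$$

*Proof.* Choose $m$ with $\delta_r(m)\le1/4$. For large $n$ we have $\theta_+^m\le2$. Put
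$$g_k(e)=\frac1{h(e)}\sum_yu(y)\,\mathbb P\big(G-e^-\text{ has an open path from }e^+\text{ to }y\text{ with length in }[k,l)\big)$$
and $\tilde u(e)=u(e^+)/h(e)$. Removing the first edge of a path gives
$$g_0\le\tilde u+\theta Pg_0,\qquad g_{k+1}\le\theta Pg_k.$$
Also $g_k$ decreases in $k$. Iterating $j$ times and averaging over $j<m$ gives
$$g_0\le2\sum_{j<m}P^j\tilde u+2K_mg_0,\qquad g_{k+m}\le2K_mg_k .$$
For $g\ge0$ we have $\|2K_mg\|_r\le2\pi(g)+\frac12\|g\|_r$. Therefore
$$\|g_0\|_r\le4m\|\tilde u\|_r+4\pi(g_0),\qquad \|g_{jm}\|_r\le2^{-j}\|g_0\|_r+4\pi(g_0).$$
Here $\|\tilde u\|_r\le C\|u\|_r$ and $\pi(g_0)\le C\|T_{0,l}u\|_1$. Finally,
$$T_{k,l}u(x)\le\mathbf 1_{k=0}\,u(x)+p\sum_{e^-=x}h(e)g_{\max(k-1,0)}(e).$$
Since $p\deg(x)\le C$, Jensen's inequality finishes the proof. ∎

We record the consequences for admissible $p$. Taking $u=1$, $k=0$ and $l=\infty$ gives
$$\|w\|_r\le C_r\ \text{ for every }r<\infty,\qquad\text{and so}\quad\max w=n^{o(1)}.\tag{3}$$

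Next, $\|Tu\|_1=n^{-1}\sum_y\chi_yu(y)\le C\chi\|u\|_2$, so $\|Tu\|_r\le C_r\chi\|u\|_r$. Root each tree in the tree-graph inequality at a leaf. Apply this bound at each edge and Hölder's inequality at each internal vertex. For $k\ge2$ this gives the first of
$$\mathbb EY_k\le C_kn\chi^{2k-3},\qquad \mathbb E\sum_{i\ne j}|\mathcal C_i|^k|\mathcal C_j|^k\le(\mathbb EY_k)^2,\qquad\operatorname{Var}Y_k\le\mathbb EY_{2k}.\tag{4}$$
The second is BK, and it implies the third.

Fix $\ell=2\lceil C_0\log n\rceil$ with $C_0$ large. By Lemma 3 and (3), with $D=\operatorname{diag}(w)$,
$$\|T_{\ell/2,\infty}\mathbf 1_y\|_4\le C\chi_y/n,\qquad \|T_{\ell/2,\infty}D\|_F\le C\chi.\tag{5}$$
Put $S=T_{0,\ell}$ and $U=T_{\ell,\infty}$, so that $T\le S+U$. At most $C\rho^j$ non-backtracking walks of length $j$ start at a given vertex. Hence
$$\text{the row sums of }S\text{ and }\|S\|_{\rm op}\text{ are at most }C\ell\,\theta_+^{\ell}=n^{o(1)}.\tag{6}$$

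## 4. The triangle diagram

Define
$$\nabla=\frac1{n\rho}\sum_{e=(v,u)}\sum_{y,z}\tau^{G-e}(u,y)\,\tau^{G-e}(y,z)\,\tau^{G-e}(z,v)\,w(v)w(y)w(z).$$

**Lemma 4.** For admissible $p$, $\ \nabla\le C\chi^3/n+o(1)$.

*Proof.* Let $Q$ be the adjacency matrix divided by $\rho$. Its row sums are bounded. Bound each $\tau^{G-e}$ by $S^{G-e}+U$ and expand.

In terms containing $U$, replace $S^{G-e}$ by $S$. Such a term becomes $n^{-1}\operatorname{tr}(QX_1DX_2DX_3D)$ with $X_i\in\{S,U\}$. By (3), (5) and (6), terms with one, two and three factors $U$ are at most
$$n^{-1/2+o(1)}\chi,\qquad n^{-1+o(1)}\chi^2,\qquad C\chi^3/n$$
respectively. It remains to show that the term $\nabla_0$ with three factors $S^{G-e}$ tends to zero.

In the unnormalised norms $|\cdot|_r$, Lemma 3 and (6) give, for $u\ge0$,
$$|T_{k,\ell}u|_2\le C2^{-k/m}|u|_2+n^{-1/2+o(1)}|u|_1,\qquad |T_{k,\ell}u|_1\le n^{o(1)}|u|_1 .$$
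Apply these repeatedly, starting from $\mathbf 1_x$. Any product of $Q$ and three copies of $S$, in any order, then has all diagonal entries at most $C$. If one copy of $S$ is replaced by $T_{k,\ell}$, the bound becomes $C2^{-k/m}+o(1)$.

For any $M>1$,
$$w(v)w(y)w(z)\le M^3+M^{-1}\big(w(v)^4+w(y)^4+w(z)^4\big).$$
By the diagonal bound and (3), the second part contributes at most $C/M$ to $\nabla_0$.

In the first part, split each connection according to whether it uses a path shorter than $k$. If all three do, they form a walk from $u$ to $v$ in $G-e$, so $v$ lies on a cycle of length at most $3k$. For each such $v$, the sum over $u,y,z$ is at most $C_k$. By (H3), for fixed $k$ and $M$,
$$\nabla_0\le C/M+M^3\big(C2^{-k/m}+o(1)\big).$$
Let $n\to\infty$, then $k\to\infty$, then $M\to\infty$. ∎

Two elementary estimates reduce our error terms to $\nabla$.

**Entering a vertex.** Put
$$b(z,v)=p^2\sum_{\substack{u,u'\sim v\\u\ne u'}}\tau^{G-v}(u,z)\tau^{G-v}(z,u'),\qquad \mathfrak B=\frac1n\sum_{v,z}w(v)w(z)b(z,v).$$
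Let $v\in\Gamma$ and $x\ne v$. Let $N$ count the $\Gamma$-neighbours of $v$ that are connected to $x$ in $\Gamma-v$. Then $\tau^\Gamma(v,x)=\mathbb E[1-(1-p)^N]$ and $pN\le C$. The tree-graph inequality gives
$$p^2\,\mathbb EN(N-1)\le\sum_z\tau(x,z)b(z,v).\tag{7}$$
Consequently
$$c\,p\,\mathbb EN\le\tau^\Gamma(v,x),\qquad 0\le p\,\mathbb EN-\tau^\Gamma(v,x)\le\sum_z\tau(x,z)b(z,v).\tag{8}$$
Apply the first inequality with $\Gamma=G-vu$ to the sum over $u'$ in $b$. Comparing with the terms $y=z$ of $\nabla$ gives $\mathfrak B\le C\nabla$.

**Distinct clusters.** Put $J^\Gamma(x,x')=\sum_{y,z}\tau^\Gamma(x,y)\chi_y\tau^\Gamma(y,z)\chi_z\tau^\Gamma(z,x')$. For percolation on $\Gamma$ and $k\in\{2,3\}$,
$$\mathbb E\Big[\prod_{i\le k}|\mathcal C(x_i)|;\ \text{the clusters are distinct}\Big]\ge\prod_{i\le k}\chi^\Gamma_{x_i}-\sum_{i<j}J^\Gamma(x_i,x_j)\prod_{l\ne i,j}\chi^\Gamma_{x_l}.\tag{9}$$
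To prove this, reveal the clusters in order. If the earlier ones have union $A$, the next factor has conditional mean $\chi^{\Gamma-A}_{x_j}$. By BK,
$$0\le\chi^\Gamma_{x_j}-\chi^{\Gamma-A}_{x_j}\le\sum_{z\in A}\tau^\Gamma(x_j,z)\chi_z.$$
In the error term with $z\in\mathcal C(x_i)$, use the tree-graph bound
$$\mathbb E[|\mathcal C(x_i)|;z\in\mathcal C(x_i)]\le\sum_y\tau^\Gamma(x_i,y)\chi_y\tau^\Gamma(y,z).$$
Given $\mathcal C(x_i)$, a further distinct cluster contributes at most its unconditioned mean. This gives (9).

## 5. The Lyapunov function and sharp moments

Let $\xi(e)=\chi_{e^+}^{G-e^-}$ be the expected size of the cluster beyond $e$. Our Lyapunov function is its pairing with the left Perron vector:
$$\Lambda=\frac1{n\rho\kappa}\sum_eh(\bar e)\xi(e)=\pi(\xi/h).$$

**Lemma 5.** Let $p$ be admissible. Then $\Lambda\asymp\chi$. If $\theta\ge1/2$, then
$$0\le\kappa^{-1}-(1-\theta)\Lambda\le C\chi\mathfrak B.\tag{10}$$
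If $\chi\to\infty$, then $\theta\to1$, $\ \|\xi/(\Lambda h)-1\|_r\to0$ for every $r<\infty$, and $\Lambda=\chi(1+o(1)+O(\nabla))$.

*Proof.* Summing (8) over $x$ with $\Gamma=G$ gives
$$p\sum_{e^-=v}\xi(e)\le C\chi_v,\qquad 0\le1+\frac pn\sum_e\xi(e)-\chi\le\chi\mathfrak B.\tag{11}$$
Together with $1\le\xi(e)\le\chi_{e^+}$, this shows $\Lambda\asymp\chi$.

By BK, $0\le\chi^{G-e}_{e^+}-\xi(e)\le\tau^{G-e}(e^+,e^-)\chi_{e^-}$. So (8), with $\Gamma=G-e$ and $v=e^+$, gives
$$0\le1+pB\xi(e)-\xi(e)\le\sum_z\chi_zb(z,e^+)+\tau^{G-e}(e^+,e^-)\chi_{e^-}.$$
Multiply by $h(\bar e)/(n\rho\kappa)$ and sum. The middle expression becomes $\kappa^{-1}-(1-\theta)\Lambda$. For the last term use
$$p\sum_{u\sim v}\tau^{G-vu}(u,v)\le p^2\sum_{\substack{u,u'\sim v\\u\ne u'}}\tau^{G-v}(u,u')\le\sum_zb(z,v).$$
This proves (10). Its lower bound holds for every $\theta$, so $\chi\to\infty$ forces $\theta\to1$.

Now let $\chi\to\infty$ and put $g=\xi/h$. By (3), $\|g\|_r\le C_r\Lambda$. Iterating $g\le1/h+\theta Pg$ gives $g\le Cm+\theta_+^mK_mg$ for each fixed $m$. Hence
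$$\|g\|_2\le\big(1+o(1)+C\delta_2(m)\big)\Lambda.$$
Since $m$ is arbitrary and $\pi(g)=\Lambda$, we get $g/\Lambda\to1$ in $L^2$. Interpolation gives convergence in every $L^r$. Thus $\frac pn\sum_e\xi(e)\sim\Lambda$, and (11) gives the last claim. ∎

**Lemma 6.** For admissible $p$,
$$n\chi'(p)\ge\sum_e\xi(e)\xi(\bar e)-n\rho\chi^2\nabla.\tag{12}$$
If also $\chi\to\infty$, then
$$\chi'\ge\rho\kappa\chi^2(1-o(1)-C\nabla),\qquad \mathbb EY_3=\beta n\chi^3(1+o(1)+O(\nabla)).\tag{13}$$

*Proof.* Russo's formula reads
$$n\chi'=\sum_e\mathbb E^{G-e}\big[|\mathcal C(e^-)||\mathcal C(e^+)|;\ \mathcal C(e^-)\ne\mathcal C(e^+)\big].\tag{14}$$
Now (9) gives (12). If $\chi\to\infty$, Lemma 5 gives $\sum_e\xi(e)\xi(\bar e)\sim n\rho\kappa\Lambda^2$. This proves the first part of (13).

Let
$$\Sigma=p^3\sum_v\sum\xi(e_1)\xi(e_2)\xi(e_3),$$
where the inner sum is over distinct edges leaving $v$. By Lemma 5 and Hölder's inequality, $\Sigma\sim\beta n\Lambda^3$.

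Three vertices in one cluster are joined to some $v$ by open paths that meet only at $v$. Treating separately the case in which a path is trivial, BK gives
$$\mathbb EY_3\le\Sigma+3\sum_v\chi_v^2=\Sigma+O(n\chi^2).$$

For the lower bound, count quadruples $(v,y_1,y_2,y_3)$ such that the $y_i$ lie in distinct clusters of $G-v$, each joined to $v$ by an open edge. A triple $(y_1,y_2,y_3)$ has at most one such $v$. If the three clusters contain $N_1,N_2,N_3$ neighbours of $v$, the probability that all are joined to $v$ is
$$\prod_i\big(1-(1-p)^{N_i}\big)\ge\prod_ipN_i-\sum_ip^2N_i(N_i-1)\prod_{j\ne i}pN_j .$$
Sum over quadruples and take expectations. Revealing the clusters one at a time and using (7) and (11), the subtracted terms total at most
$$C\sum_{v,z}\chi_v^2\chi_zb(z,v)\le Cn\chi^3\mathfrak B.$$
By (9) with $\Gamma=G-v$, and (11), the main terms total at least
$$\Sigma-C\sum_v\chi_v\,p^2\sum_{\substack{u,u'\sim v\\u\ne u'}}J^{G-v}(u,u').$$
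By (8), $p\sum_{u'\ne u}J^{G-v}(u,u')\le CJ^{G-vu}(u,v)$. So the last display is at least $\Sigma-Cn\chi^3\nabla$. ∎

For $a>0$, define $p_a$ by $\chi(p_a)=an^{1/3}$.

**Lemma 7.** There is $\eta>0$ such that $p_a$ is admissible for every fixed $a\in(0,\eta]$. Moreover, at $p_a$, for every integer $L\ge1$,
$$\mathbb E\sum_i|\mathcal C_i|^2\,\mathbf 1\{|\mathcal C_i|<L\}\le Cn\sqrt L.\tag{15}$$

*Proof.* We claim that for some $\eta>0$ and all large $n$,
$$\chi'\ge\eta\rho\chi^2\quad\text{whenever }\theta\le1+\eta\text{ and }\chi\le\eta n^{1/3}.\tag{16}$$
Otherwise, along a subsequence, there is an admissible $p$ with $\chi=o(n^{1/3})$ and $\chi'=o(\rho\chi^2)$. Then $\nabla\to0$. Since $\xi\ge1$, (12) forces $\chi\to\infty$. This contradicts (13).

If the conditions in (16) hold at $p$, integration gives
$$\chi(p')\le\frac1{\eta\rho(p-p')}\qquad(p'<p).\tag{17}$$
Suppose $\rho p_a\ge1+\delta$ along a subsequence, with $0<\delta\le\eta$. By (17), $\chi(1/\rho)$ is bounded. So $p=1/\rho$ is admissible and has $\chi\mathfrak B\to0$. This contradicts (10) at $\theta=1$. Hence $p_a$ is admissible, and $\rho p_a\to1$ by Lemma 5.

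For (15) we use the entropy method of [DM, Hu2]. Put $p=p_a$ and $p'=p(1-k^{-1/2})$. Explore $\mathcal C(x)$ one edge at a time. At most $C\rho|\mathcal C(x)|$ edges are examined. By the chain rule, the relative entropy of the exploration under $p'$ with respect to $p$ is at most
$$\frac{(p-p')^2}{p(1-p)}\,C\rho\,\chi_x(p')\le\frac{C\chi_x(p')}k .$$
Relative entropy bounds $(\sqrt{\mathbb P_p(A)}-\sqrt{\mathbb P_{p'}(A)})^2$ for each event $A$ determined by the exploration. With Markov's inequality at $p'$, this gives $\mathbb P_p(|\mathcal C(x)|\ge k)\le C\chi_x(p')/k$. By (17), the sum over $x$ is at most $Cn/\sqrt k$. Now sum over $k\le L$. ∎

## 6. The contact matrix is nearly of rank one

In this section $p=p_a$ with $a\le\eta$ fixed, so $\nabla\le Ca^3+o(1)$. Put $L=\lceil n^{3/5}\rceil$. Call a cluster **large** if it has at least $L$ vertices, and **small** otherwise.

Let $F(e,f)$ be the probability that $e^+$ and $f^+$ lie in a common large cluster of $G-e^--f^-$.

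**Lemma 8.** $\ \sum_{e,f}F(e,f)F(\bar e,\bar f)\le(\rho\kappa\chi)^2(1+Ca^3+o(1))$.

*Proof.* Norms and means in this proof refer to $L^2(\pi\otimes\pi)$. Let $t_k(e,f)$ be the probability that $G-e^--f^-$ has an open path of length at least $k$ from $e^+$ to $f^+$. Put $\varphi_k(e,f)=t_k(e,f)/(h(e)h(f))$, and let $\mu$ be the mean of $\varphi_\ell$.

*Step 1: $\varphi_\ell$ is nearly constant.* Removing the first edge gives $\varphi_{k+1}\le\theta(P\otimes I)\varphi_k$. Removing the last gives the same with $I\otimes P$. Since $\varphi_k$ decreases in $k$, for fixed $m$ we get
$$\varphi_\ell\le\theta_+^{2m}(K_m\otimes K_m)\varphi_{\ell-2m}.$$
By (5), $\|\varphi_{\ell-2m}\|\le C\chi/n$. Also $\varphi_{\ell-2m}-\varphi_\ell\le CS(e^+,f^+)$, so by (6) the mean of $\varphi_{\ell-2m}$ is at most $\mu+n^{-1+o(1)}$. The operator $K_m\otimes K_m-\Pi\otimes\Pi$ has norm at most $2\delta_2(m)$. Thus
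$$\|\varphi_\ell\|\le\mu+\big(C\delta_2(m)+o(1)\big)\chi/n.$$
As $m$ is arbitrary and $\mu\le C\chi/n$, we conclude that $\|\varphi_\ell-\mu\|=o(\chi/n)$.

*Step 2: the size of $\mu$.* Apply (8) with $\Gamma=G-e^-$, $x=e^+$ and each $v\notin\{e^-,e^+\}$. The edges $f$ leaving $e^-$ or $e^+$ number at most $C\rho$. Hence
$$p\sum_ft_0(e,f)\le C+\xi(e)+\sum_{z,v}\tau(e^+,z)b(z,v).$$
Multiply by $p$ and sum over $e$, using (11) and $p\sum_e\tau(e^+,z)\le C\chi_z$. This gives
$$p^2\sum_{e,f}t_0(e,f)\le n\chi(1+Ca^3+o(1)).$$
By Step 1, the left side is at least $\theta^2n^2(\mu+o(\chi/n))$. Therefore $\|\varphi_\ell\|\le(\chi/n)(1+Ca^3+o(1))$.

*Step 3: short connections.* Order the paths of length less than $\ell$ from $x$ to $y$, and condition on a given one being the first that is open. On the other edges this is a decreasing event. By Harris's inequality, the conditional mean of $|\mathcal C(x)|$ is at most $\ell\max_v\chi_v$. Markov's inequality gives
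$$F(e,f)\le t_\ell(e,f)+\frac{\ell\max_v\chi_v}L\,S(e^+,f^+).$$
By (3) and (6), the last term has norm at most $\chi n^{-3/5-1/2+o(1)}=o(\chi/n)$. So
$$\|F/(h\otimes h)\|\le(\chi/n)(1+Ca^3+o(1)).$$
Since $\pi(e)=\pi(\bar e)$, Cauchy–Schwarz bounds the sum in the lemma by $(n\rho\kappa)^2\|F/(h\otimes h)\|^2$. ∎

Let $s_i=|\mathcal C_i|$, and let $\Delta_{ij}$ count the edges of $G$ between $\mathcal C_i$ and $\mathcal C_j$. Put $\alpha=(1-p)\rho\kappa/n$.

**Proposition 9.**
$$\mathbb E\sum_{i\ne j\text{ large}}(\Delta_{ij}-\alpha s_is_j)^2\le\rho^2\chi^2\,(Ca^3+o(1)).$$

*Proof.* Expand the square. By (4),
$$\alpha^2\,\mathbb E\sum s_i^2s_j^2\le(\alpha n\chi)^2.$$

Summed over *all* pairs $i\ne j$, the expectation of $\Delta_{ij}s_is_j$ is $(1-p)n\chi'$, by (14). By (15), pairs containing a small cluster contribute at most $C\rho n\sqrt L\max_v\chi_v=o(n\rho\chi^2)$. So (13) gives, for large pairs,
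$$\alpha\,\mathbb E\sum\Delta_{ij}s_is_j\ge(\alpha n\chi)^2(1-Ca^3-o(1)).$$

Finally, $\sum\Delta_{ij}^2$ counts pairs $(e,f)$ with $e^+,f^+$ in one large cluster and $e^-,f^-$ in another. The case $f=\bar e$ is impossible. By BK, the case $f=e$ contributes at most $Cn\rho(\max_v\chi_v/L)^2=o(\rho^2\chi^2)$.

In the remaining case, both edges are closed, and the increasing events defining $F(e,f)$ and $F(\bar e,\bar f)$ occur disjointly. Neither event depends on the edges $e,f$. By BK and Lemma 8,
$$\mathbb E\sum\Delta_{ij}^2\le(1-p)^2(\rho\kappa\chi)^2(1+Ca^3+o(1))=(\alpha n\chi)^2(1+Ca^3+o(1)).$$
The leading terms cancel. ∎

## 7. Proof of Theorem 1

We first show that Fact A is stable under perturbation of the rates.

**Lemma 10.** Assume (1) and fix $\lambda$, with $q=q_0+\lambda$. Let $r_{ij}=r_{ji}\ge0$, and put $\Xi_{ij}=|r_{ij}-qx_ix_j|\mathbf 1_{i\ne j}$. If $\|\Xi\|_F=o(\sigma_2)$, then the ordered mass vectors of the graphs $\{\zeta_{ij}\le r_{ij}\}$ and $\{\zeta_{ij}\le qx_ix_j\}$ differ by $o_{\mathbb P}(1)$ in $\ell^2$.

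*Proof.* Let $H^-$ and $H^+$ be the intersection and union of the two graphs. Let $V(H)$ denote the sum of the squared component masses of $H$. By (2), it suffices to prove $V(H^+)-V(H^-)\to0$ in probability. By Fact A, $V(H^-)$ is tight. So we may work on the event $\Omega=\{V(H^-)\le M\}$, with $M$ fixed.

Suppose $i,j$ are connected in $H^+$ but not in $H^-$. Then there are $k\ge1$ and vertices $i=i_0,j_0,\dots,i_k,j_k=j$ such that:

* $i_l$ and $j_l$ share a component of $H^-$, and these $k+1$ components are distinct;
* each $j_{l-1}i_l$ is an edge of $H^+\setminus H^-$.

Given $H^-$, the second condition has probability at most $\prod_l\Xi_{j_{l-1}i_l}$.

For the first condition, reveal $H^-$ with all the listed vertices deleted. On $\Omega$, this smaller graph has $V\le M$. If $i_l\ne j_l$, then either they are adjacent or both attach to one component of the smaller graph. These events use disjoint sets of edges for different $l$. Each has conditional probability at most $(q+q^2M)x_{i_l}x_{j_l}$.

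Put $A=I+(q+q^2M)xx^{\mathsf T}$. Since $q\sigma_2\to1$, we have $\|A\|_{\rm op}\le C_M/\sigma_2$. Summing over all lists,
$$\mathbb E[V(H^+)-V(H^-);\Omega]\le\sum_{k\ge1}x^{\mathsf T}A(\Xi A)^kx\le C_M\sum_{k\ge1}\Big(\frac{C_M\|\Xi\|_F}{\sigma_2}\Big)^k\to0.\qquad∎$$

### Definition of $p_c$

The estimates at $p_a$ hold for each fixed $a\le\eta$, with constants independent of $a$. By diagonalisation, choose $a=a_n\to0$, with $a\ge1/\log n$, so slowly that their finitely many $o(1)$ terms are all at most $a^3$. This includes $|\rho p_a-1|$. Put
$$p_0=p_a,\qquad\chi_0=an^{1/3},\qquad p_c=p_0+\frac1{\rho\kappa\chi_0}.$$
Then $\rho p_c\to1$. For fixed $\lambda$ and large $n$ we have $p(\lambda)>p_0$.

### The large clusters

Give each large $p_0$-cluster the mass $x_i=\beta^{1/3}n^{-2/3}s_i$. By (4) and (13), $Y_2$ and $Y_3$ have relative variance $O(a^3)$. By (15), small clusters contribute at most $Cn\sqrt L$ and $CnL^{3/2}$ to their means. These are polynomially small fractions of the totals. Also $\max s_i^4\le Y_4$. Hence
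$$\sigma_2=\beta^{2/3}a\,(1+O_{\mathbb P}(a^{3/2})),\qquad\sigma_3=\beta^2a^3(1+O_{\mathbb P}(a^{3/2})),\qquad\max x_i=O_{\mathbb P}(a^{5/4}).$$
So (1) holds in probability with $q_0=\beta^{-2/3}/a$.

Couple all values of $p$ by giving the edges independent standard exponential labels, and opening an edge when its label is at most $-\log(1-p)$. Condition on the $p_0$-configuration. Clusters $i,j$ are then joined by a $p(\lambda)$-open edge exactly when $\zeta_{ij}\le t\Delta_{ij}$. Here the $\zeta_{ij}$ are independent standard exponentials that do not depend on $\lambda$, and
$$t=\log\frac{1-p_0}{1-p(\lambda)}=\frac{p(\lambda)-p_0}{1-p_0}\big(1+O(1/\chi_0)\big)=O\Big(\frac1{\rho\chi_0}\Big).$$
Substituting the definitions gives
$$t\alpha s_is_j=(q_0+\lambda+o(1))\,x_ix_j,\tag{18}$$
with the same $o(1)$ for all $i,j$. By Proposition 9, the rates $r_{ij}=t\Delta_{ij}$ satisfy
$$\|\Xi\|_F=O_{\mathbb P}(a^{3/2})+o(\sigma_2)=o_{\mathbb P}(\sigma_2).$$

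Pass to subsequences along which these conditions hold almost surely, and apply Fact A and Lemma 10 conditionally. This proves (a), including joint convergence, for percolation restricted to the union of the large $p_0$-clusters.

### Restoring the small clusters

Let $\tilde Y_2(p)$ be the sum of squared cluster sizes in this restricted graph. Fix $\lambda$. Choose $M\ge1$ with $\beta^{2/3}M>\mathbb E\|\mathbf Z(\lambda)\|^2+1$ for all $n$, and put $p_*=\min(p(\lambda),p_M)$. This sequence is admissible, so $\max_v\chi_v(p_*)\le n^{1/3+o(1)}$ by (3).

The difference $Y_2(p_*)-\tilde Y_2(p_*)$ counts pairs of vertices that are connected, but not within the restricted graph. For such a pair, a shortest connecting chain of $p_0$-clusters contains a small cluster $A$. Each of the two vertices either lies in $A$, or is connected in $G-A$ to an open boundary edge of $A$. The two connections are edge-disjoint.

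Condition on $A$ being a $p_0$-cluster. Its boundary edges, at most $C\rho|A|$ in number, are independently $p_*$-open with probability at most $t$. The edges of $G-A$ are unconditioned. By BK, the expected number of pairs associated with $A$ is at most
$$\big(|A|+Ct\rho|A|\max_v\chi_v(p_*)\big)^2\le n^{o(1)}|A|^2 .$$
By (15),
$$\mathbb E[Y_2(p_*)-\tilde Y_2(p_*)]\le n^{13/10+o(1)}=o(n^{4/3}).\tag{19}$$

Now $\tilde Y_2(p_*)\le\tilde Y_2(p(\lambda))$, and $\beta^{2/3}n^{-4/3}\tilde Y_2(p(\lambda))\Rightarrow\|\mathbf Z(\lambda)\|^2$. By (4), $n^{-4/3}Y_2(p_*)$ is bounded in $L^2$, and hence uniformly integrable. Therefore
$$\limsup\ \beta^{2/3}n^{-1/3}\chi(p_*)\le\mathbb E\|\mathbf Z(\lambda)\|^2 .$$
By the choice of $M$, this forces $p_*=p(\lambda)$ for large $n$. Then (19) and (2) prove (a), and uniform integrability proves (b).

### Proof of (c)

Multiplying $p_c$ by $1+o(n^{-1/3})$ preserves (18), and so preserves (a) and (b). It therefore suffices to show $\rho p_c=1+o(n^{-1/3})$.

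We bound $\mathfrak B$ at $p_a$, first for fixed $a$. Split each of its two connections into a short one, of length less than $\ell$, and a long one.

* **Two long connections.** By (5) and Hölder's inequality, $\sum_zw(z)U(u,z)U(z,u')\le C\chi_u\chi_{u'}/n$. By (3), the total contribution is at most $C\chi^2/n$.
* **One long connection.** By (5), every entry of $U$ is at most $n^{-3/4+o(1)}\chi$. By (3) and (6), the contribution is at most $n^{-5/12+o(1)}$.
* **Two short connections.** Together with $v$, the two paths contain a cycle. So one has length at least $k_0=\lceil\mathrm{girth}/2\rceil-1$. Two vertices are joined by at most one path of length $k_0$, and hence by at most $d(d-1)^{k-k_0}$ paths of length $k\ge k_0$. Every entry of $T_{k_0,\ell}$ is thus at most $n^{o(1)}(d-1)^{-k_0}$. By (3) and (6), the contribution is at most $n^{-1/3-\varepsilon/2+o(1)}$.

Hence $\chi\mathfrak B\le Ca^3+o(1)$. Include this $o(1)$ in the choice of $a_n$. Lemma 5 then gives
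$$1-\rho p_0=\frac{1+O(a^3)}{\kappa\chi_0}.$$
So $\rho p_c=1+O(a^2n^{-1/3})$, as required. ∎
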